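\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate,1]{leftmargin=*}
\setlist[itemize,1]{leftmargin=*}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\mf}{\mathfrak}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\ve}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\ad}{ad}
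\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Kak}{Kak}

\begin{document}

\title[Kakutani rigidity of abelian unipotent actions]{Kakutani rigidity of higher rank abelian unipotent actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Kakutani invariant of every ergodic abelian unipotent action on a finite volume quotient of a connected semisimple Lie group. In particular, such an action is loosely Kronecker if and only if it is horocyclic. For irreducible lattices in center-free groups without compact factors, we classify these actions up to Kakutani equivalence: outside the horocyclic case, every Kakutani equivalence is affine up to a displacement along the orbits.
\end{abstract}

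\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Kakutani equivalence lies between measurable isomorphism and orbit equivalence. For unipotent actions on homogeneous spaces, the two extremes are understood. Isomorphisms are algebraic by the work of Ratner and Witte \cite{Rat82,Wit85,Rat91}, while orbit equivalence does not distinguish free ergodic actions of $\R^n$. We determine where Kakutani equivalence falls for abelian unipotent groups of any dimension. Following \cite{FN79,KKVW26}, two $\R^n$-actions are \textbf{Kakutani equivalent} if one is isomorphic to a tempered time change of the other; see \S\ref{sec:kak}.

\subsection{Kakutani equivalence of unipotent flows}
Ratner showed that horocycle flows are loosely Kronecker and that their Cartesian squares are not, and she introduced an invariant separating the Cartesian powers \cite{Rat78,Rat79,Rat81}. Kanigowski, Vinhage and Wei \cite{KVW21} studied this invariant for all unipotent flows on semisimple quotients. In terms of the polynomial slow entropy $GR$, they proved that it equals $GR-3$ for cocompact lattices and lies in $[GR-4,GR-3]$ in general. Lindenstrauss and Wei \cite{LW25} proved that a Kakutani equivalence between such flows is algebraic unless they are loosely Kronecker. Nguyen and Wei \cite{NW26} extended this to $\mf{sl}_2$-induced flows on quotients of non-semisimple groups.

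\subsection{Higher rank abelian unipotent actions}
Let $G$ be a connected semisimple Lie group with Lie algebra $\fg$, let $\Gamma<G$ be a lattice, and let $\mu$ be the Haar probability measure on $X=G/\Gamma$. Let $\fu\subset\fg$ be an abelian subalgebra of $\ad$-nilpotent elements, of dimension $n\geq1$. A choice of basis makes the action of $U=\exp\fu$ on $X$ an $\R^n$-action, called an \textbf{abelian unipotent action}. It is \textbf{horocyclic} if $\fu$ is the sum of the positive eigenspaces of $\ad H$ for some $H\in\fg$ that is \textbf{split}, meaning that $\ad H$ is diagonalizable over $\R$.

Kanigowski, Kunde, Vinhage and Wei \cite{KKVW26} extended Ratner's invariant to $\R^n$-actions and proved that ergodic abelian horocyclic actions are loosely Kronecker. They present this as the first half of a higher rank analogue of the results for flows. We supply the converse, the value of the invariant, and rigidity. For time changes satisfying transverse regularity assumptions, rigidity results of a different kind are due to Ravotti and Wei \cite{RW26}.

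\subsection{Statement of Results}

\subsubsection{The Kakutani invariant}
Define an increasing filtration of $\fg$ by
\[
F_{-1}=\fu,\qquad F_i=\{Y\in\fg:[\fu,Y]\subset F_{i-1}\}\quad(i\geq0).
\]
Thus $F_0$ is the normalizer of $\fu$, and $F_i=\fg$ for large $i$. Put
\[
\kappa(\fu)=\sum_{i\geq0}\dim(\fg/F_i)-\dim\fu .
\]

\begin{theorem}\label{thm:invariant}
Let $G$ be a connected semisimple Lie group, $\Gamma<G$ a lattice, and $\alpha$ an ergodic abelian unipotent action of $\exp\fu$ on $G/\Gamma$. Then
\[
h^{\Kak}_{\mu,\log}(\alpha)=\kappa(\fu).
\]
Moreover, $\alpha$ is loosely Kronecker if and only if $\kappa(\fu)=0$, if and only if $\alpha$ is horocyclic.
\end{theorem}

For $n=1$ one has $\kappa(\fu)=GR-3$, so the formula of \cite{KVW21} holds for all lattices. For a $k$-dimensional subgroup of the first row unipotent group of $\SL_m(\R)$, one finds $\kappa=(k+1)(m-1-k)$.

\subsubsection{Kakutani rigidity}

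\begin{theorem}\label{thm:rigidity}
Let $G,G'$ be connected semisimple Lie groups with trivial center and no compact factors, let $\Gamma,\Gamma'$ be irreducible lattices in them, and let $U,U'$ be abelian unipotent subgroups of dimension $n\geq 1$. Suppose that $U$ is not horocyclic and that $\psi:G/\Gamma\to G'/\Gamma'$ is a Kakutani equivalence between the two actions. Then there are an isomorphism $\phi:G\to G'$ and $q\in G'$ such that
\begin{equation}\label{eq:affine}
\phi(\Gamma)=\Gamma',\qquad q\,\phi(U)\,q^{-1}=U',
\end{equation}
and $\psi(g\Gamma)\in U'q\,\phi(g)\Gamma'$ for almost every $g\in G$.
\end{theorem}

In particular, the time change is cohomologous to a linear one. Any two free loosely Kronecker $\R^n$-actions are Kakutani equivalent \cite{FN79}, so we obtain the following classification.

\begin{corollary}
Two abelian unipotent $\R^n$-actions on quotients as in Theorem~\ref{thm:rigidity} are Kakutani equivalent if and only if both are horocyclic or \eqref{eq:affine} holds for some $\phi$ and $q$.
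\end{corollary}

\begin{remark}
Theorem~\ref{thm:rigidity} is false without irreducibility when $n\geq2$. In the product of a horocycle flow with a non-horocyclic $\R^{n-1}$-action, the lattice of the first factor can be changed without changing the Kakutani class. We do not classify the actions for reducible lattices. Theorem~\ref{thm:invariant} does apply to them.
\end{remark}

The proofs for flows renormalize by the diagonal subgroup of a Jacobson--Morozov triple. In higher rank no split element need normalize $U$, and the Kakutani balls need not contain a copy of $\mf{sl}_2(\R)$. We renormalize instead by nearest point projection in a symmetric space (Lemma~\ref{lem:renorm}). We recover an $\mf{sl}_2(\R)$ by combining orbit pieces of size $R$ with Kakutani balls for time $R^\beta$, at a critical exponent $\beta$ (\S\ref{sec:critical}). As in \cite{LW25}, a spectral gap is then essential. We use it to extend the regularity of $\psi$ from these directions to all of $G$.

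\subsection*{Structure of the paper}
\S\ref{sec:prelim} collects background. \S\ref{sec:bodies} introduces an algebraic model for Kakutani balls. In \S\ref{sec:matchings} we show that matchings come from this model and prove Theorem~\ref{thm:invariant}. \S\ref{sec:limits} studies maps at degenerating scales, and \S\ref{sec:rigidity} proves Theorem~\ref{thm:rigidity}.

\section{Preliminaries}\label{sec:prelim}

We write $C_R=[-R,R]^n$, $m$ for Lebesgue measure on $\R^n$, $d=\dim\fg$, and $gY=\Ad(g)Y$. A Cartan involution $\vartheta$ gives a Euclidean norm $|\cdot|$ on $\fg$, with unit ball $B$ and operator norm $\|\cdot\|$. The simple ideals are $\fg_j$, with projections $\pi_j$. The notation $\lesssim$ means $\leq$, or $\subset$ for sets, up to a constant factor, and $\asymp$ means $\lesssim$ in both directions.

Lemmas~\ref{lem:renorm} and \ref{lem:kappa}--\ref{lem:matching} hold for every connected semisimple $G$. Elsewhere, except in \S\ref{sec:proofInv}, $G$ has trivial center and no compact factors and is viewed inside $\GL(\fg)$, and $\Gamma$ is a product of irreducible lattices.

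\subsection{Kakutani equivalence}\label{sec:kak}
A \textbf{Kakutani equivalence} from $(X,\mu,\alpha)$ to $(X',\mu',\alpha')$ is an isomorphism $\psi$ from a tempered time change of $\alpha$ to $\alpha'$. We use only the following consequences \cite[Lemma 2.2, Proposition 2.4]{KKVW26}, which also hold for $\psi^{-1}$. The density of $\psi_*\mu$ is bounded above and below, and
\[
\psi(\alpha_tx)=\alpha'_{\rho(x,t)}\psi(x),
\]
where the maps $\rho(x,\cdot)$ are uniformly bi-Lipschitz and $\rho(x,t)=Jt+o(|t|)$ almost surely, with $J\in\GL_n(\R)$.

Given a finite partition $\mathcal P$, the ball $B_R(x,\ve,\mathcal P)$ consists of those $y$ for which some diffeomorphism $h$ of $C_R$, equal to the identity near $\partial C_R$, satisfies
\[
\|h'-\id\|_\infty+\frac{m\{t\in C_R:\mathcal P(\alpha_{h(t)}x)\neq\mathcal P(\alpha_ty)\}}{m(C_R)}<\ve .
\]
Let $K_R(\ve,\mathcal P)$ be the least number of such balls covering measure greater than $1-\ve$. Then
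\[
h^{\Kak}_{\mu,\log}(\alpha)=\sup_{\mathcal P}\lim_{\ve\to0}\liminf_{R\to\infty}\frac{\log K_R(\ve,\mathcal P)}{\log R}.
\]
This is a Kakutani invariant, it vanishes for loosely Kronecker actions, and the supremum may be taken along any increasing generating sequence of partitions \cite[\S4]{KKVW26}.

\subsection{Standard estimates}
\begin{enumerate}[label=(P\arabic*)]
\item\label{P:remez} \emph{Remez inequality} \cite[\S3]{KM98}. Fix a finite-dimensional space $\mathcal V$ of analytic functions on $\R^n$ or $G$, and a compact cube or ball $Q$. There is $c>0$ such that for every normed space $W$ and every nonzero $f\in\mathcal V\otimes W$, the set $\{|f|\leq\ve\max_Q|f|\}$ has relative measure $O(\ve^c)$ in $Q$. Also, the first derivatives of $f$ on $Q$ are $O(\max_Q|f|)$. For polynomials of bounded degree, both statements pass to all cubes by scaling.
\item\label{P:semi} \emph{Semialgebraic sets} \cite{BCR98}. A semialgebraic family of nonempty sets has a semialgebraic selection. In a semialgebraic family of functions of one variable, the number of intervals of monotonicity is bounded. A semialgebraic function of $L$ that tends to $0$ at infinity is $O(L^{-c})$ for some $c>0$.
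\item\label{P:lattice} \emph{Lattices}. Outside a set of measure $O(N^{-1})$, every point of $X$ is $h\Gamma$ with $\|h\|\leq N^{O(1)}$ \cite{KM99}. If $\gamma\in\Gamma$ acts nontrivially on $\fg_j$, then $\|(\gamma-1)\pi_j\|\gtrsim\|\gamma\|^{-O(1)}$. For a lattice in a simple group this is discreteness. For other irreducible lattices it follows from arithmeticity \cite{Mar91} and Liouville's inequality.
\item\label{P:free} If $\Gamma$ is irreducible, every $\gamma\in\Gamma\setminus\{e\}$ acts nontrivially on every $\fg_j$ \cite[Ch.~V]{Rag72}, so its normal closure is $G$. Hence, if a subspace $\mf h\subset\fg$ is not an ideal, the analytic set $\{g:g\gamma g^{-1}\mf h=\mf h\}$ is null.
\end{enumerate}

\subsection{Renormalization}
A \textbf{body} is a compact convex symmetric neighborhood $\ft$ of $0$ in $\fg$. It defines a norm $|\cdot|_\ft$ and an operator norm $\|\cdot\|_\ft$. Since $\det\Ad g=1$, we have $\|g^{-1}\|_\ft\lesssim\|g\|_\ft^{d-1}$.

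\begin{lemma}\label{lem:renorm}
For every body $\ft$ there is $a\in G$ such that, with constants independent of $\ft$,
\[
\|aga^{-1}\|\lesssim\|g\|_\ft^{O(1)}\quad(g\in G),\qquad |aY|\lesssim\|\ad Y\|_\ft\quad(Y\in\fg).
\]
\end{lemma}
\begin{proof}
By John's theorem we may assume that $|\cdot|_\ft$ is Euclidean. The Euclidean norms on $\fg$ form a nonpositively curved symmetric space, in which the $G$-orbit of $|\cdot|$ is closed and totally geodesic. Nearest point projection to this orbit is $1$-Lipschitz and $G$-equivariant. Let $Y\mapsto|aY|$ be the projection of $|\cdot|_\ft$. Then $g$ displaces it no more than it displaces $|\cdot|_\ft$, which gives the first inequality.

Differentiating at $g=e$ bounds the symmetric part of $\ad(aY)$ by $O(\|\ad Y\|_\ft)$. The squared Hilbert--Schmidt norms of the symmetric and antisymmetric parts differ by $\operatorname{tr}((\ad Y)^2)=O(\|\ad Y\|_\ft^2)$. This gives the second inequality.
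\end{proof}

Suppose that $[\ft,\ft]\lesssim\ft$. Then $a\ft\lesssim B$. For small $\delta$, the Campbell--Hausdorff series converges on $\delta\ft$ with uniform estimates in $|\cdot|_\ft$, and $\exp(\delta\ft)$ has Haar measure $\asymp\vol(\delta\ft)$. We use these facts without further comment.

\section{Homogeneous Kakutani balls}\label{sec:bodies}

We construct a higher rank version of the algebraic Kakutani balls of \cite{Rat79,KVW21}. The filtration $(F_i)$ is the analogue, modulo $\fu$, of the one that governs slow entropy in \cite{KKVW22}. Let $E_{-1}=\fu$, and for $i\geq0$ let $E_i$ be the orthogonal complement of $F_{i-1}$ in $F_i$. Then $\kappa(\fu)=\sum_{i\geq-1}i\dim E_i$.

\begin{lemma}\label{lem:kappa}
We have $\kappa(\fu)\geq0$, with equality if and only if $\fu$ is horocyclic.
\end{lemma}
\begin{proof}
Let $\fu^\perp$ be the annihilator of $\fu$ for the Killing form. Since $\ad F_0$ preserves the filtration and $\ad\fu$ lowers it, $F_0\subset\fu^\perp$. Hence $\kappa(\fu)\geq0$, with equality exactly when $F_0=\fu^\perp$ and $F_1=\fg$.

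In that case $E_1=\vartheta\fu$ and $E_0=F_0\cap\vartheta F_0$. The space $[E_{-1},E_1]$ is $\vartheta$-stable and lies in $F_0$, so it lies in $E_0$. Thus $E_{-1}\oplus E_0\oplus E_1$ is a grading. Its grading derivation is inner, so $\fu$ is horocyclic.

Conversely, if $\fu$ is horocyclic then $F_0=\fu^\perp$. Commutativity of $\fu$ gives $[\fu,\fg]\subset\fu^\perp$, so $F_1=\fg$.
\end{proof}

\subsection{Frames}
A \textbf{frame} is a linear map $\iota:\R^n\to\fg$, not necessarily injective, whose values commute and are $\ad$-nilpotent. Put $u_t=\exp\iota(t)$ and, for $L\geq1$,
\[
D_L=B+\iota(C_L),\qquad \fk_L=\{Y\in\fg:u_tY\in D_L\text{ for all }t\in C_L\}.
\]
We abbreviate the norms of the body $\fk_L$ to $|\cdot|_L$ and $\|\cdot\|_L$. Objects attached to a second frame $\iota'$ carry primes.

\begin{lemma}\label{lem:bodies}
\begin{enumerate}[label=(\alph*)]
\item Uniformly over a bounded set of frames, $\fk_{2L}\asymp\fk_L$ and $[\fk_L,\fk_L]\lesssim\fk_L$, and $\|u_t\|_L+\|\ad\iota(t)\|_L\lesssim1$ for $|t|\lesssim L$.
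\item For a fixed frame with image $\fu$, we have $|\sum Y_i|_L\asymp\sum L^i|Y_i|$ for $Y_i\in E_i$. Hence $\vol\fk_L\asymp L^{-\kappa(\fu)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The map $t\mapsto u_tY$ is a polynomial of bounded degree, so \ref{P:remez} gives everything except the bracket estimate. Let $Y,Z\in\fk_L$ and $t\in C_L$. Write $u_tY=b_1+v_1$ and $u_tZ=b_2+v_2$ with $b_i\in B$ and $v_i\in\iota(C_L)\subset\fk_L$. Then $|b_i|_L\lesssim1$, so
\[
u_t[Y,Z]=[b_1,b_2]+[v_1,b_2]-[v_2,b_1]\in O(1)D_L .
\]
(b) If $Y\in F_i$, the polynomial $u_tY$ has degree at most $i+1$, and its term of degree $i+1$ lies in $\fu$. This gives the upper bound. Conversely, bounding the coefficients of degree $i$ of $u_tY$ modulo $\fu$ gives $\operatorname{dist}(Y,F_{i-1})\lesssim L^{-i}|Y|_L$ for $i\geq0$. Finally, $|Y|\lesssim L|Y|_L$.
\end{proof}

\begin{lemma}\label{lem:matching}
Fix an injective frame. If $\delta$ is small and $Y\in\delta\fk_L$, there is a smooth map $s:C_L\to\R^n$ with
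\[
|s(t)-t|\lesssim\delta L,\qquad\|s'(t)-\id\|\lesssim\delta,\qquad u_{s(t)}\exp(Y)u_{-t}\in\exp(O(\delta)B).
\]
\end{lemma}
\begin{proof}
In the norm $|\cdot|_L$, the map $t\mapsto u_tY$ is $O(\delta)$ and has derivative $O(\delta/L)$. The inverse function theorem in this norm gives $\exp(u_tY)=u_{\sigma(t)}\exp w(t)$ with $w(t)\in\bigoplus_{i\geq0}E_i$, where $\iota\circ\sigma$ and $w$ obey the same bounds. Take $s(t)=t-\sigma(t)$ and use Lemma~\ref{lem:bodies}(b).
\end{proof}

\subsection{Matchings in the group}
The next lemma is a converse. Its constants are uniform over bounded sets of frames and depend on a bi-Lipschitz constant $\Lambda$. For $g\in G$, let $\Delta_L(g)$ be the least $\Delta$ with $g\fk_L\subset\Delta\fk'_L$ and $g^{-1}\fk'_L\subset\Delta\fk_L$.

\begin{lemma}\label{lem:remez}
Let $0\in E\subset C_L$ with $m(E)\geq\theta\,m(C_L)$, and let $h:E\to\R^n$ be $\Lambda$-bi-Lipschitz with $h(0)=0$. Suppose that $b(t)=u'_{h(t)}gu_{-t}$ satisfies $\|b(t)\|\leq2$ on $E$.
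\begin{enumerate}[label=(\alph*)]
\item We have $\Delta_L(g)\lesssim\theta^{-O(1)}$.
\item If moreover $\iota'=\iota$, $\theta\gtrsim1$, and $\|b(t)-1\|\leq\delta$ and $|h(t)-t|\leq\delta L$ on $E$, with $\delta$ small, then $g\in\exp(O(\delta)\fk_L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Consider the pairs $(t,s)$ with $t\in C_L$, $|s|\lesssim L$ and $\|u'_sgu_{-t}\|\leq2$. They form a member of a fixed semialgebraic family. Choose a selection $s(t)$ by \ref{P:semi}, and put $\tilde b(t)=u'_{s(t)}gu_{-t}$. On each line parallel to an axis, $s$ has variation $O(L)$ and $\tilde b$ has variation $O(1)$. So $|\partial_is|+L\|\partial_i\tilde b\|\lesssim\theta^{-1}$ for all $i$ on a set $E'\subset E$ with $m(E')\geq m(E)/2$. Since
\begin{equation}\label{eq:derivative}
(\partial_i\tilde b)\,\tilde b^{-1}=\ad\big(\iota'(\partial_is)-\tilde b\,\iota(e_i)\big),
\end{equation}
we get $\tilde b(t)D_L\lesssim\theta^{-1}D'_L$ on $E'$. The same holds for $b(t)$, because $b(t)\tilde b(t)^{-1}$ is bounded and fixes the image of $\iota'$ pointwise.

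For $Y\in\fk_L$ and $t\in E'$ we therefore have $u'_{h(t)}gY=b(t)u_tY\in O(\theta^{-1})D'_L$. The set $h(E')$ has measure $\gtrsim\theta L^n$, so \ref{P:remez} gives $|gY|'_L\lesssim\theta^{-O(1)}$. Exchanging the frames gives the bound for $g^{-1}$.

(b) Make the selection subject to $|s-t|\leq\delta L$ and $\|\tilde b-1\|\leq\delta$. Now $|\partial_is-e_i|+L\|\partial_i\tilde b\|\lesssim\delta$ on half of $E$. There \eqref{eq:derivative} gives $\|\tilde b^{\pm1}-1\|_{D_L}\lesssim\delta$, so that for $Y\in\fk_L$,
\[
u_t(g^{-1}Y-Y)=(\tilde b^{-1}-1)u_{s(t)}Y+(u_{s(t)}-u_t)Y\in O(\delta)D_L .
\]
By \ref{P:remez}, $\|g^{-1}-1\|_L\lesssim\delta$. Write $g=b(0)=\exp Z$ with $|Z|\lesssim\delta$. The logarithmic series gives $\|\ad Z\|_L\lesssim\delta$. Hence $[\iota(t),Z]$, and with it $u_tZ-Z$, lies in $O(\delta)\fk_L$ for $t\in C_L$. Thus $|Z|_L\lesssim\delta$.
\end{proof}

\section{Matchings in \texorpdfstring{$G/\Gamma$}{G/Gamma} and the Kakutani invariant}\label{sec:matchings}

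A matching of two orbits in $X$ could use many different lifts to $G$. We show that, in the non-horocyclic case, one lift accounts for nearly all of it. For flows, results of this type are central to \cite{KVW21,LW25}.

\subsection{Volume decay}
Call $\fg_j$ a \textbf{horocyclic factor} of $\fu$ if $\pi_j\fu$ is horocyclic, possibly zero, and is contained in $\fu$. Thus $\fu$ is horocyclic exactly when every $\fg_j$ is a horocyclic factor.

For a split element $H$, let $\fg^{\leq r}$ and $\fg^{<r}$ be the sums of the eigenspaces of $\ad H$ with eigenvalues $\leq r$ and $<r$. Call $H$ \textbf{adapted} to $\fu=\iota(\R^n)$ if its eigenvalues are rational, $\fu\subset\fg^{\leq-1}$, and $\pi_j\fu\not\subset\fg^{<-1}$ whenever $\pi_j\fu\neq0$. Put
\begin{equation}\label{eq:frames}
a_R=\exp((\log R)H),\qquad\iota_R(t)=a_R\,\iota(Rt)\qquad(R\geq1).
\end{equation}
These frames are bounded. They converge to the component $\iota_\infty$ of $\iota$ in the $(-1)$-eigenspace. Finally, define
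\[
v_j(\iota,L)=\vol\{Y\in\fg_j:\|\ad Y\|_L\leq1\},
\]
the volume being taken in $\fg_j$. It is $O(1)$ by Lemma~\ref{lem:renorm}.

\begin{lemma}\label{lem:thin}
Let $\iota$ be a frame with image $\fu$.
\begin{enumerate}[label=(\alph*)]
\item If $\fg_j$ is not a horocyclic factor of $\fu$, then $v_j(\iota,L)\lesssim L^{-c}$ for some $c>0$.
\item If $\fu$ is not horocyclic and $H$ is adapted, then $\min_jv_j(\iota_R,L)\lesssim L^{-c}$ for some $c>0$, uniformly in $R\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first prove a claim. \emph{Suppose that $L\to\infty$ along a sequence of frames $\jmath\to\jmath_*$, that $\pi_j\jmath_*\neq0$, and that $v_j(\jmath,L)\gtrsim1$. Then $\fg_j$ is a horocyclic factor of the image of $\jmath_*$.}

Let $\mf n$ be the set defining $v_j(\jmath,L)$, and let $B_j=B\cap\fg_j$. By Lemma~\ref{lem:renorm}, the volume bound and the Cartan decomposition, $\mf n\asymp e^{\ad Z}B_j$ for some $Z\in\fg_j$ with $\ad Z$ symmetric. Take a unit vector $Y\in\fg_j$ commuting with $Z$. Then $Y\in O(1)\mf n$, so $u_tY-Y\in O(1)\fk_L$ for $t\in C_L$, and hence $|Y|_L\lesssim1$. Since $\fg_j$ is simple, the iterated brackets of $Y$ with at most $d$ elements of $\mf n$ have convex hull comparable to $\mf n$. Thus $\mf n\lesssim\fk_L$.

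The Killing form is bounded on $\mf n\times\jmath(C_L)$, since both sets act boundedly in the norm $|\cdot|_L$. Moreover, $e^{\ad Z}B_j$ is its own polar for this form. Altogether,
\begin{equation}\label{eq:sandwich}
\pi_j\jmath(C_L)\lesssim e^{\ad Z}B_j\lesssim B+\jmath(C_L).
\end{equation}
In particular, the largest eigenvalue of $e^{\ad Z}$ is $\asymp L$.

Conjugate $Z$ into a closed Weyl chamber by the maximal compact subgroup. Pass to a subsequence along which the conjugating elements converge and each simple root of $Z$ is bounded or tends to infinity. The sum of the root spaces on which $e^{\ad Z}\to\infty$ then converges to the nilradical $\mf v$ of a proper parabolic subalgebra. By \eqref{eq:sandwich}, unit vectors in this sum are within $o(1)$ of the image of $\jmath$, so $\mf v$ is abelian. Therefore exactly one simple root is unbounded, and it has coefficient one in every root of $\mf v$. So all unbounded eigenvalues are $\asymp L$. Dividing \eqref{eq:sandwich} by $L$ and passing to the limit gives $\pi_j\jmath_*(\R^n)\subset\mf v\subset\jmath_*(\R^n)$. This proves the claim.

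The volume of a convex symmetric set is comparable to the largest determinant of a tuple of its vectors. So $v_j(\iota,L)$ and $\sup_R\min_jv_j(\iota_R,L)$ are comparable to semialgebraic functions of $L$. By \ref{P:semi}, it suffices to show that they tend to $0$. For (a), this is the claim.

If (b) fails, the claim applies, for every $j$ with $\pi_j\fu\neq0$, along a sequence with $R\to R_*\in[1,\infty]$. If $R_*<\infty$, a conjugate of $\fu$ is horocyclic, a contradiction. If $R_*=\infty$, the image of $\iota_\infty$ is the direct sum, over these $j$, of nonzero abelian horocyclic subalgebras $\mf v_j\subset\fg_j$, and $\ad H=-1$ on $\mf v_j$. Each $\mf v_j$ is its own centralizer in $\fg_j$. Hence $\pi_jH$ differs by an element of $\mf v_j$ from the element defining the grading in the proof of Lemma~\ref{lem:kappa}, and is conjugate to it under $\exp\mf v_j$. It follows that $\fg_j\cap\fg^{\leq-1}=\mf v_j$. So $\fu\subset\bigoplus\mf v_j$, with equality by dimension. This is again a contradiction.
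\end{proof}

\subsection{Separation of lifts}

\begin{lemma}\label{lem:separation}
There is $\eta>0$ with the following property. Let $\ft$ be a body and $V\geq1$, with $\vol\{Y\in\fg_j:\|\ad Y\|_\ft\leq1\}\leq V^{-1}$. Then the set of points of $X$ fixed by some $g$ with $\|g\|_\ft\leq V^\eta$ and $g|_{\fg_j}\neq\id$ has measure $O(V^{-\eta})$.
\end{lemma}
\begin{proof}
Put $N=V^\eta$, which we may assume large. Replacing $\ft$ by $a\ft$, we may take $a=e$ in Lemma~\ref{lem:renorm}. Fix a compact ball $Q$ around $e$ in $G$. By \ref{P:lattice}, outside measure $O(N^{-1})$, points have the form $hh_0\Gamma$, where $h\in Q$ and $h_0$ is one of $N^{O(1)}$ elements of norm at most $N^{O(1)}$. An element $g$ as in the statement that fixes this point is $h\gamma h^{-1}$, with $\gamma\in h_0\Gamma h_0^{-1}$ and $\|\gamma\|\leq N^{O(1)}$. There are $N^{O(1)}$ pairs $(h_0,\gamma)$, and $\|(\gamma-1)\pi_j\|\geq N^{-O(1)}$ for each of them.

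Fix one pair. Write $\gamma_h=h\gamma h^{-1}$ and $M=\max_{h\in Q}\|\gamma_h\|_\ft$. The derivative of $\gamma_h$ in the direction $Y$ is $\ad(Y-\gamma_hY)\,\gamma_h$. By \ref{P:remez}, it follows that
\[
\|\ad(h(1-\gamma)Y)\|_\ft\lesssim M^d\qquad(h\in Q,\ |Y|\leq1).
\]
Choose $Y\in\fg_j$ such that $Z=(1-\gamma)Y$ has $|Z|\geq N^{-O(1)}$. By irreducibility of $\fg_j$, the convex hull of $\pm QZ$ contains a ball in $\fg_j$ of radius $\gtrsim|Z|$. The volume hypothesis now forces $M\geq V^{1/d^2}N^{-O(1)}$.

By \ref{P:remez}, the set $\{h\in Q:\|\gamma_h\|_\ft\leq N\}$ has measure at most $V^{-c}N^{O(1)}$, with $c>0$ independent of $\eta$. Sum over all pairs and take $\eta$ small.
\end{proof}

Call a bounded set of frames \textbf{separated} on $X$ if, for some $\eta\in(0,1)$ and uniformly over the set,
\begin{equation}\label{eq:separated}
\mu\{x:gx=x\text{ for some }g\neq e\text{ with }\|g\|_L\leq L^\eta\}\lesssim L^{-\eta}.
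\end{equation}
Lemmas~\ref{lem:thin} and \ref{lem:separation}, together with \ref{P:free}, give the following.

\begin{corollary}\label{cor:separated}
A frame with image $\fu$ is separated if each irreducible factor of $(G,\Gamma)$ contains a simple ideal that is not a horocyclic factor of $\fu$. If $\Gamma$ is irreducible, $\fu$ is not horocyclic and $H$ is adapted, then the whole family \eqref{eq:frames} is separated.
\end{corollary}

\subsection{The main proposition}
Fix a separated set of frames and a bi-Lipschitz constant $\Lambda$. Given a power of two $L_0$, call $b\in G$ \textbf{$L$-good} if $\Delta_{L'}(b)\leq(L')^{\eta/3}$ for all powers of two $L'\in[L_0,L]$.

\begin{proposition}\label{prop:main}
For every $\ve>0$ there are $L_0$ and $\delta_0>0$, and for each frame $\iota$ in the set there is $X_\ve\subset X$ with $\mu(X_\ve)>1-\ve$, such that the following holds. Let $\iota'$ be a frame with $\|\iota'-\iota\|\leq\delta_0$, let $R\geq L_0$, and let $h:C_R\to\R^n$ be $\Lambda$-bi-Lipschitz. Suppose that for all $t$ in a measurable set $A\subset C_R$,
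\[
u_tx\in X_\ve,\qquad u'_{h(t)}y=b(t)u_tx,\qquad\|b(t)-1\|\leq\delta\leq\delta_0 .
\]
\begin{enumerate}[label=(\alph*)]
\item The set of $t\in A$ for which $b(t)$ is not $R$-good has measure at most $\ve\,m(C_R)$.
\item If $\ve\leq1/4$, $\iota'=\iota$, $m(A)\geq m(C_R)/2$ and $|h(t)-t|\leq\delta R$ on $A$, then $y\in\exp(O(\delta)\fk_R)x$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $X_\ve$ be the complement of the sets in \eqref{eq:separated}, over all powers of two $L\geq L_0$, with $L_0$ large. Let $A_L$ be the set of $t\in A$ for which $b(t)$ is $L$-good. If $\delta_0$ is small in terms of $L_0$, then $A_{L_0}=A$.

Let $L\geq L_0$ be a power of two, and let $t_1,t_2\in A_L$ with $|t_1-t_2|\lesssim L$. The element
\[
u_{t_1-t_2}\,b(t_2)^{-1}\,u'_{h(t_2)-h(t_1)}\,b(t_1)
\]
fixes $u_{t_1}x\in X_\ve$, and its norm $\|\cdot\|_L$ is $O(L^{2\eta/3})\leq L^\eta$. So it is trivial:
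\begin{equation}\label{eq:samelift}
b(t_2)=u'_{h(t_2)-h(t_1)}\,b(t_1)\,u_{t_1-t_2}.
\end{equation}
Fix a small $c>0$. Suppose that $A_L$ has density at least $L^{-c}$ in a cube of side $L$. Then \eqref{eq:samelift} and Lemma~\ref{lem:remez}(a) give $\Delta_{2L}(b(t_1))\lesssim L^{O(c)}$ for every $t_1\in A_L$ in that cube, so all these points lie in $A_{2L}$. Covering $C_R$ by $O((R/L)^n)$ cubes, we obtain
\[
m(A_L\setminus A_{2L})\lesssim L^{-c}\,m(C_R)\qquad(L\leq R).
\]
Summing over $L\geq L_0$ proves (a).

In case (b), the set $A_R$ fills at least a quarter of $C_R$, and \eqref{eq:samelift} holds for all $t_1,t_2\in A_R$. Lemma~\ref{lem:remez}(b) gives $b(t_1)\in\exp(O(\delta)\fk_R)$. Finally, $y=u_{t_1-h(t_1)}\cdot u_{-t_1}b(t_1)u_{t_1}\cdot x$, and both factors lie in $\exp(O(\delta)\fk_R)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:invariant}}\label{sec:proofInv}
Let $\iota$ parametrize $\fu$, and write $\kappa=\kappa(\fu)$.

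\subsubsection{The upper bound}
It suffices to treat partitions $\mathcal P$ with null boundaries. Fix $\ve>0$, a compact set $X_1$ with $\mu(X_1)>1-\ve/2$, and then a small $\delta$. Choose $a$ with $a\fk_R\lesssim B$. For $x\in a^{-1}X_1$, the set $\exp(\frac\delta3\fk_R)x$ has measure $\gtrsim_\delta R^{-\kappa}$. Taking a maximal disjoint family of such sets, we cover $a^{-1}X_1$ by $O_\delta(R^\kappa)$ sets $\exp(\delta\fk_R)x_i$.

Let $y\in\exp(\delta\fk_R)x_i$. Lemma~\ref{lem:matching} gives $s$ such that $u_{s(t)}x_i$ is $O(\delta)$-close to $u_ty$. Cutting off $s(t)-t$ in a collar of width $\sqrt\delta R$ gives a diffeomorphism $h$ of $C_R$, equal to the identity near the boundary, with $\|h'-\id\|_\infty\lesssim\sqrt\delta$. The names agree unless $t$ lies in the collar or $u_ty$ is $O(\delta)$-close to $\partial\mathcal P$. By the ergodic theorem, $y\in B_R(x_i,\ve,\mathcal P)$ for all such $y$ outside a set of total measure $o(1)$. Thus $K_R(\ve,\mathcal P)\lesssim R^\kappa$.

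\subsubsection{The lower bound}
Suppose that $\kappa>0$. Divide $G$ by its compact factors and its center. The image of $\Gamma$ is a lattice, contained in a product of irreducible lattices \cite[Ch.~V]{Rag72}. Discard those irreducible factors all of whose simple ideals are horocyclic factors of $\fu$. This gives a factor $\bar X$ of $X$, on which $\R^n$ acts through a frame that is separated by Corollary~\ref{cor:separated}. The discarded part of $\fu$ is a horocyclic direct summand, so $\kappa$ is unchanged by Lemma~\ref{lem:kappa}. Partitions pull back to $X$, so we may work on $\bar X$.

Apply Proposition~\ref{prop:main} with $\ve=1/10$, and fix a small $\delta\leq\delta_0$. Take a compact subset of $\bar X_{1/10}$ of measure greater than $9/10$. Partition it into finitely many sets, so that any two points of one set differ by some $b$ with $\|b-1\|\leq\delta$. Let $\mathcal P$ consist of these sets and the complement $P_0$.

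Outside a set of measure $o(1)$, a point $y$ has $u_ty\in P_0$ for at most a fifth of all $t\in C_R$. If such a point lies in $B_R(x,\ve',\mathcal P)$, with $\ve'$ small in terms of $\delta$, then Proposition~\ref{prop:main}(b) gives $y\in\exp(O(\delta)\fk_R)x$. This set has measure $O(R^{-\kappa})$. Hence $K_R(\ve',\mathcal P)\gtrsim R^\kappa$.

This proves the formula. If $\kappa>0$, then $\alpha$ is not loosely Kronecker. If $\kappa=0$, then $\alpha$ is horocyclic by Lemma~\ref{lem:kappa}, and hence loosely Kronecker by \cite[Theorem 1.11]{KKVW26}.\qed

\section{Limits of scales}\label{sec:limits}

From now on $\Gamma$ and $\Gamma'$ are irreducible, and $\psi:X\to X'$ is a measurable bijection such that $\psi_*\mu$ has density bounded above and below.

\subsection{Scales and their limit groups}
Fix a nonprincipal ultrafilter on $\mathbb N$. All limits in $k$ are taken along it, and ``for most $k$'' refers to it. Let $\mathbf X$ be the ultrapower of $(X,\mu)$ with its Loeb measure \cite{Loe75}. Sequences in $G$ act on $\mathbf X$ preserving the measure, and $\psi$ induces a map $\mathbf X\to\mathbf X'$ preserving null sets.

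A \textbf{scale} is a sequence $\ft=(\ft_k)$ of bodies with $[\ft_k,\ft_k]\subset2\ft_k$. By Lemma~\ref{lem:renorm}, $a_k\ft_k\lesssim B$ for some $a_k\in G$. The scale is \textbf{thin} if $\vol\ft_k\to0$. Otherwise it is \textbf{round}, and then $a_k\ft_k\asymp B$.

Call a sequence $(Y_k)$ in $\fg$ bounded or null according to the behavior of $|Y_k|_{\ft_k}$. Bounded sequences modulo null sequences form a $d$-dimensional Lie algebra $\fl(\ft)$. Exponentials of bounded sequences generate a subgroup $G(\ft)$ of the ultrapower of $G$, and exponentials of null sequences form a normal subgroup $G^\circ(\ft)$. By the Campbell--Hausdorff formula, $\LL(\ft)=G(\ft)/G^\circ(\ft)$ is a connected Lie group with Lie algebra $\fl(\ft)$. It acts on the $\sigma$-algebra $\mathcal B(\ft)$ of sets in $\mathbf X$ that are $G^\circ(\ft)$-invariant modulo null sets. The action on $L^2(\mathcal B(\ft))$ is continuous, since a diagonal argument would otherwise produce an element of $G^\circ(\ft)$ acting nontrivially.

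Semisimple subalgebras persist under small deformations of the bracket \cite{PR67}. Hence every embedding $\mf{sl}_2(\R)\to\fl(\ft)$ is represented by embeddings $\mf{sl}_2(\R)\to\fg$, and these integrate to homomorphisms $\sigma_k:\SL_2(\R)\to G$.

\begin{lemma}\label{lem:free}
If $\ft$ is thin, almost every point of $\mathbf X$ has trivial stabilizer in $G(\ft)$.
\end{lemma}
\begin{proof}
We may assume that $\ft_k\lesssim B$. The limits in $\fg$ of bounded sequences form a proper subalgebra $\mf h$, and elements of $G(\ft)$ converge to elements of the corresponding connected subgroup $M$. Almost every point of $\mathbf X$ converges to some $g\Gamma$. If its stabilizer is nontrivial, then $g\gamma g^{-1}\in M$ for some $\gamma\in\Gamma\setminus\{e\}$. By \ref{P:free}, this is impossible if $\mf h$ is an ideal, and otherwise it confines $g$ to a null set.
\end{proof}

Call $Y\in\fl(\ft)$ \textbf{noncompact} if $\exp(\R\ad Y)$ is unbounded on $\fl(\ft)/\rad\fl(\ft)$.

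\begin{lemma}\label{lem:mixing}
If $Y$ is noncompact, the flow $\exp(sY)$ is weakly mixing on $\mathcal B(\ft)$.
\end{lemma}
\begin{proof}
By Moore's theorem \cite[Theorem 1.1]{Moo80}, a vector fixed by $\exp(\R Y)$ in a unitary representation is fixed by a connected normal subgroup modulo which $\exp(\R\ad Y)$ is bounded. The Lie algebra of this subgroup contains a copy of $\mf{sl}_2(\R)$. Let $f$ be an eigenfunction of mean zero. Applying the theorem to $f\otimes\bar f$ shows that this copy fixes $f$.

Represent $f$ by functions $f_k\in L^2_0(X)$ and the copy by $\sigma_k$. Then $\|f_k\circ\sigma_k(g_k)-f_k\|_2\to0$ for every bounded sequence $g_k$ in $\SL_2(\R)$. Since $\Gamma$ is irreducible, $L^2_0(X)$ has a strong spectral gap (see \cite{KS09} and the references there). In particular, no nontrivial homomorphism $\SL_2(\R)\to G$ has almost invariant vectors in $L^2_0(X)$. There are finitely many such homomorphisms up to conjugacy, so $f=0$.
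\end{proof}

\subsection{Continuity at a pair of scales}
Fix $\ve_0>0$ so small that, for every scale in $\fg$ or $\fg'$, the image of $\exp(10\ve_0\ft)$ in $\LL(\ft)$ contains no nontrivial subgroup, and all sets $\exp(3\ve_0\ft_k)x$ have measure less than $1/10$.

\begin{definition}
Let $\ft,\ft'$ be scales in $\fg,\fg'$.
\begin{enumerate}[label=(\roman*)]
\item The map $\psi$ is \textbf{roughly continuous} at $(\ft_k,\ft'_k)$ if, for each $Y\in\ve_0\ft_k$, we have $\psi(\exp(Y)x)\in\exp(2\ve_0\ft'_k)\psi(x)$ on a set of measure at least $3/4$. It is roughly continuous at $(\ft,\ft')$ if this holds for most $k$.
\item It is \textbf{continuous} at $(\ft,\ft')$ if, for each $g\in G^\circ(\ft)$, we have $\psi(gx)\in G^\circ(\ft')\psi(x)$ almost everywhere on $\mathbf X$.
\item A continuous $\psi$ \textbf{intertwines} $Y\in\fl(\ft)$ with $Y'\in\fl(\ft')$ if, for each $s\in\R$, we have $\psi(\exp(sY)x)\in G^\circ(\ft')\exp(sY')\psi(x)$ almost everywhere.
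\end{enumerate}
\end{definition}

By a diagonal argument, continuity is equivalent to the following: for every $\ve>0$ there is $\ve'>0$ such that, for most $k$,
\begin{equation}\label{eq:modulus}
\mu\{x:\psi(\exp(Y)x)\notin\exp(\ve\ft'_k)\psi(x)\}\leq\ve\qquad\text{for all }Y\in\ve'\ft_k .
\end{equation}
In particular, it implies rough continuity at $(c\ft,\ft')$ for some $c>0$.

\begin{lemma}\label{lem:soft}
\begin{enumerate}[label=(\alph*)]
\item If $\psi$ is roughly continuous at $(\ft,\ft')$ and $\ft$ is round, then $\ft'$ is round.
\item If $\psi$ is continuous at $(\ft,\ft')$, there is a conull set on which $y\in G^\circ(\ft)x$ implies $\psi(y)\in G^\circ(\ft')\psi(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By Fubini's theorem there is $x$, with $a_kx$ in a fixed compact set, such that the defining inclusion holds for half of all $Y\in\ve_0\ft_k$. So $\exp(2\ve_0\ft'_k)\psi(x)$ has measure $\gtrsim1$.

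(b) Apply \eqref{eq:modulus} with $\ve=2^{-i}$. By Markov's inequality and the Borel--Cantelli lemma, for almost every $x$ and all large $i$, we have $\psi(\exp(Y)x)\in\exp(2^{-i}\ft')\psi(x)$ for nine tenths of all $Y\in\ve'\ft$. Two such points in one $G^\circ(\ft)$-orbit have a common such neighbor for every large $i$.
\end{proof}

Suppose that $\ft'$ is thin. For $g\in G(\ft)$, let
\[
\Omega_g=\{x\in\mathbf X:\psi(gx)\in G(\ft')\psi(x)\}.
\]
By Lemma~\ref{lem:free}, the element of $G(\ft')$ appearing here is unique. Let $\bc(g,x)\in\LL(\ft')$ be its class. If two of the terms in
\begin{equation}\label{eq:cocycle}
\bc(hg,x)=\bc(h,gx)\,\bc(g,x)
\end{equation}
are defined, then so is the third, and the identity holds.

\subsection{From continuity to equivariance}
The next proof passes from a subgroup to its normalizer, as in the isomorphism rigidity theorems of \cite{Rat82,Wit85}.

\begin{proposition}\label{prop:equivariance}
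Let $\ft,\ft'$ be thin, and let $\psi$ and $\psi^{-1}$ be continuous at $(\ft,\ft')$ and $(\ft',\ft)$. Suppose that $\psi$ intertwines a noncompact $\ad$-nilpotent $Y_0\in\fl(\ft)$ with some element of $\fl(\ft')$. Then there is a Lie algebra isomorphism $\Phi:\fl(\ft)\to\fl(\ft')$ such that $\psi$ intertwines every $Y$ with $\Phi Y$, and $\psi^{-1}$ intertwines $\Phi Y$ with $Y$.
\end{proposition}
\begin{proof}
By continuity, $\Omega_g$ and $\bc(g,\cdot)$ are $\mathcal B(\ft)$-measurable and depend only on the class of $g$ in $\LL(\ft)$. By \eqref{eq:modulus}, as $g\to e$ we have $\mu(\Omega_g)\to1$ and $\bc(g,\cdot)\to e$ in measure. Hence those $g$ for which $\bc(g,\cdot)$ is almost everywhere defined and constant form a closed subgroup $\LL_0$. The constant is a continuous homomorphism $\Phi$ on $\LL_0$. Let $\fl_0$ be the Lie algebra of $\LL_0$. We claim:
\begin{equation}\label{eq:rule}
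\text{if $Z$ is noncompact, $Z,gZ\in\fl_0$ and $\mu(\Omega_g)>0$, then $g\in\LL_0$.}
\end{equation}
Put $z_s=\exp(sZ)$. By \eqref{eq:cocycle}, the set $\Omega_g$ is $z_s$-invariant, hence conull by Lemma~\ref{lem:mixing}, and
\[
\bc(g,z_sx)=\Phi(gz_sg^{-1})\,\bc(g,x)\,\Phi(z_s)^{-1}.
\]
So $f(x,y)=\bc(g,x)^{-1}\bc(g,y)$ satisfies $f(z_sx,z_sy)=\Phi(z_s)f(x,y)\Phi(z_s)^{-1}$. Thus $\Ad f$ is an equivariant map from a weakly mixing flow to a linear flow. By Poincar\'e recurrence, it takes values in the subspace of bounded orbits, where the linear flow is isometric. So it is constant, and $f(x,y)f(y,w)=f(x,w)$ shows that $\Ad f=\id$. Then $f$ is central, hence invariant, hence trivial. This proves \eqref{eq:rule}.

In particular, $\fl_0$ contains the normalizer of every subalgebra of $\fl_0$ that contains $Y_0$. Let $\mf r$ and $\mf n$ be the radical and the nilradical of $\fl(\ft)$. The algebra $\R Y_0+\mf n$ is nilpotent, so successive normalizers show that it lies in $\fl_0$. It is normalized by $\mf r$, so $\mf r\subset\fl_0$. Modulo $\mf r$, the element $Y_0$ lies in the nilradical of a minimal parabolic subalgebra $\mf p$. Successive normalizers again give $\mf p\subset\fl_0/\mf r$. Finally, for every $g$, the algebra $\mf p\cap g^{-1}\mf p$ contains a nonzero split element, by the Bruhat decomposition. So \eqref{eq:rule} applies to all $g$ near $e$, and $\LL_0=\LL(\ft)$.

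We also write $\Phi$ for the derivative. By Lemma~\ref{lem:soft}(b), $\psi^{-1}$ intertwines $\Phi Y$ with $Y$. By Lemma~\ref{lem:free}, $\Phi$ is therefore injective. Now $\fl(\ft)$ contains a copy of $\mf{sl}_2(\R)$, and a nonzero nilpotent element of its image is noncompact and $\ad$-nilpotent. So the argument also applies to $\psi^{-1}$ and gives an injection $\fl(\ft')\to\fl(\ft)$. Hence $\Phi$ is bijective.
\end{proof}

\subsection{From rough continuity to continuity}

\begin{proposition}\label{prop:improve}
Suppose that $\psi$ is continuous at $(\fs,\fs')$ and intertwines a copy of $\mf{sl}_2(\R)$ in $\fl(\fs)$ with a copy in $\fl(\fs')$. Let $\ft\gtrsim\fs$ and $\ft'\gtrsim\fs'$ be scales, with $\ft'$ thin. If $\psi$ is roughly continuous at $(\ft,\ft')$, then it is continuous there.
\end{proposition}
\begin{proof}
Choose nonzero $Z,Y$ in the first copy with $[Z,Y]=2Y$, and let $Z',Y'\in\fl(\ft')$ be the corresponding elements. Using the homomorphisms $\sigma_k$, lift $\exp Z$ and $\exp Y$ to generators of a solvable subgroup $S\subset G(\fs)$. For $b\in S$, the function $\bc(b,\cdot)$ is a constant $b'$.

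Give $G(\ft)$ the Loeb measure of Haar measure, normalized on $\exp(\ve_0\ft)$. Consider the means on $L^\infty(G(\ft))$ that are right $G^\circ(\ft)$-invariant and give full mass to $\exp(\ve\ft)$ for every $\ve>0$. Any weak limit, as $\ve\to0$, of the uniform distributions on these sets is such a mean. These means form a compact convex set preserved by conjugation by $S$. Since $S$ is amenable, one of them, say $\mathbf m$, is fixed by $S$.

Define measures $\nu_x$ of mass at most one on $\LL(\ft')$ by
\[
\int f(x)\,\nu_x(\varphi)\,d\mu(x)=\mathbf m\Big(h\mapsto\int_{\Omega_h}f(x)\,\varphi(\bc(h,x))\,d\mu(x)\Big),
\]
for $f\in L^1(\mathbf X)$ and $\varphi\in C_c(\LL(\ft'))$. Let $g\in G^\circ(\ft)$ and $b\in S$. From \eqref{eq:cocycle} and the invariance of $\mathbf m$ we get, almost everywhere,
\begin{enumerate}[label=(\roman*)]
\item $\nu_x=\nu_{gx}\cdot\bc(g,x)$ for $x\in\Omega_g$;
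\item $\nu_x$ and $\nu_{gx}$ have masses adding to at most one for $x\notin\Omega_g$, since then $\bc(hg,x)$ and $\bc(h,gx)$ are never both defined;
\item $\nu_{bx}=b'\nu_x(b')^{-1}$.
\end{enumerate}
Let $\nu=\int\nu_x\,d\mu$, and let $W$ be the image of $\exp(2\ve_0\ft')$ in $\LL(\ft')$. Rough continuity gives $\nu(W)\geq3/4$.

By (iii), $\nu$-almost every $w$ is recurrent under conjugation by $\exp Z'$ and by $\exp Y'$. Both $\ad Z'$ and $\ad Y'$ have real spectrum, so $\Ad w$ commutes with them. That is, $wZ'-Z'$ and $wY'-Y'$ are central. Then $2wY'=[wZ',wY']=2Y'$, so $w$ commutes with $\exp Y'$. By (iii), $x\mapsto\nu_x$ is thus invariant under $\exp Y$. By (i), applied to $g\in G^\circ(\fs)$, it is $\mathcal B(\fs)$-measurable. Lemma~\ref{lem:mixing} now gives $\nu_x=\nu$ almost everywhere.

Since $\nu(W)>1/2$, (ii) shows that $\Omega_g$ is conull. By (i), $\bc(g,x)$ stabilizes $\nu$ on the right. This stabilizer is a subgroup contained in $W^{-1}W$, so it is trivial. Hence $\bc(g,x)=e$ almost everywhere.
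\end{proof}

\section{Kakutani rigidity}\label{sec:rigidity}

Assume the hypotheses of Theorem~\ref{thm:rigidity}. Both actions are ergodic by Moore's ergodicity theorem, and $U'$ is not horocyclic by Theorem~\ref{thm:invariant}. Choose frames $\iota,\iota'$ parametrizing $\fu,\fu'$ so that $J=\id$.

\begin{lemma}\label{lem:kakcont}
Suppose that $L_k\to\infty$ and $|Y_k|_{L_k}\to0$. Then for every $\delta>0$, we have $\psi(\exp(Y_k)x)\in\exp(\delta\fk'_{L_k})\psi(x)$ outside a set of measure $o(1)$.
\end{lemma}
\begin{proof}
Put $y=\exp(Y_k)x$, and take $s$ from Lemma~\ref{lem:matching}, on a cube of size a large multiple of $L_k$. The maps $h=\rho(y,\cdot)\circ s\circ\rho(x,\cdot)^{-1}$ on $C_{L_k}$ are uniformly bi-Lipschitz, and $\max|h(t)-t|=o(L_k)$ in probability.

The frame $\iota'$ is separated on $X'$. For small $\ve$, choose a compact set $K\subset\psi^{-1}(X'_\ve)$ of measure $1-O(\ve)$ on which $\psi$ is continuous. By the ergodic theorem, for $x$ outside a set of measure $o(1)$, at least half of $C_{L_k}$ consists of times $t=\rho(x,\tau)$ with $u_\tau x,\,u_{s(\tau)}y\in K$. At these times $u'_{h(t)}\psi(y)$ is $o(1)$-close to $u'_t\psi(x)$. Apply Proposition~\ref{prop:main}(b).
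\end{proof}

\subsection{The critical scale}\label{sec:critical}
For $\beta\geq0$, call a split element $H$ \textbf{$\beta$-admissible} if
\[
\fu\subset\fg^{\leq-1},\qquad F_i\subset\fg^{\leq\beta i}\quad(i\geq0).
\]

\begin{lemma}\label{lem:beta}
There is a least $\beta=\beta(\fu)$ for which a $\beta$-admissible element exists. It is a rational number in $(0,1]$, and the element can be chosen adapted to $\fu$.
\end{lemma}
\begin{proof}
Fix a maximal split abelian subalgebra $\mf a$ on which $\vartheta=-1$. By Lemmas~\ref{lem:renorm} and \ref{lem:bodies} and the Cartan decomposition, there are $H_L\in\mf a$ and isometries $g_L\in G$ with $|e^{\ad H_L}g_LY|\lesssim L^i|Y|$ for $Y\in F_i$, $i\geq-1$. In particular, $|H_L|\lesssim\log L$. Along a subsequence, $g_L\to g$ and $H_L/\log L\to H_0$. Then $g^{-1}H_0$ is $1$-admissible.

Every split element is $g^{-1}H_0$ for some $g\in G$ and $H_0\in\mf a$. For fixed $g$, admissibility is a system of rational linear inequalities in $(H_0,\beta)$, determined by the sets of roots occurring in the spaces $gF_i$. Only finitely many systems arise, so the infimum is attained at a rational point. It is positive, because $\beta=0$ would force $H=0$.

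Finally, multiplying each $\pi_jH$ by a number in $[0,1]$ preserves the conditions on $F_i$ for $i\geq0$. Taking the smallest factors that keep $\fu\subset\fg^{\leq-1}$ makes $H$ adapted.
\end{proof}

The conclusion of Theorem~\ref{thm:rigidity} is symmetric, so we may assume that $\beta:=\beta(\fu)\geq\beta(\fu')$. Fix an adapted $\beta$-admissible $H\in\fg$. From now on, $a_k$ and $\iota_k$ are given by \eqref{eq:frames}.

Choose bases of the spaces $E_i$. Give the basis vectors of $\fu$ degree $-1$ and those of $E_i$ degree $\beta i$ for $i\geq0$, and give an iterated bracket of basis vectors the sum of their degrees. The brackets of degree at most $r$ span a subspace of $\fg^{\leq r}$, and these subspaces form a Lie algebra filtration. The degrees lie in a discrete set. So there is a basis $Z_1,\dots,Z_d$ of $\fg$ made of brackets, of degrees $r_1,\dots,r_d$, such that each of these subspaces is spanned by the $Z_j$ with $r_j\leq r$. For small constants $c_1,c_2>0$, the bodies
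\[
\fs_k=c_1\conv\{\pm k^{-r_j}Z_j\},\qquad\mf b_k=c_2\,a_k^{-1}B
\]
satisfy
\[
[\fs_k,\fs_k]\subset\fs_k\subset\mf b_k,\qquad[\mf b_k,\mf b_k]\subset\mf b_k,\qquad\iota(C_k)+\fk_{k^\beta}\lesssim\fs_k .
\]
For a basis vector $Y$ of some $E_i$, of degree $r$, call the sequence $(k^{-r}Y)$ a \textbf{generator}. The generators generate $\fl(\fs)$. Define $\fs'$ in the same way, with the same $\beta$.

\begin{lemma}\label{lem:critical}
The maps $\psi$ and $\psi^{-1}$ are continuous at $(\fs,\fs')$ and $(\fs',\fs)$. For each $t\in\R^n$, the map $\psi$ intertwines $Y_t=(\iota(kt))_k$ with $(\iota'(kt))_k$. Each $Y_t$ is $\ad$-nilpotent, and some $Y_t$ is noncompact.
\end{lemma}
\begin{proof}
For small multiples of a generator, \eqref{eq:modulus} holds. This follows from the Lipschitz bound on $\rho$ for generators in $\fu$, and from Lemma~\ref{lem:kakcont} with $L_k=k^\beta$ for the others.

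Fix $\ve'>0$, and consider words of length at most $d$ in the elements $\exp(sY)$, where $Y$ is a generator and $|s|\leq\ve'$. The conjugates of the generators by these words span $\fl(\fs)$: their span grows with the allowed length until it is invariant under brackets with the generators. Choose a basis among these conjugates and use coordinates of the second kind. This writes any $g\in G^\circ(\fs)$, for most $k$, as a product of at most $d(2d+1)$ factors $\exp(sY)$ with $|s|\leq\ve'$. The number of factors does not depend on $\ve'$, so $\psi$ is continuous. The same argument applies to $\psi^{-1}$. The intertwining follows from $\rho(x,t)=t+o(|t|)$, and $\ad Y_t$ is a limit of nilpotent operators.

Suppose that no $Y_t$ is noncompact. Then all $Y_t$ lie in the radical of $\fl(\fs)$. Let $\mf h\subset\fg$ be the image of the homomorphism $(Y_k)\mapsto\lim a_kY_k$. It is generated by $\iota_\infty(\R^n)$ and the projections of the $F_i$ to the $\beta i$-eigenspaces of $\ad H$. So it is normalized by $H$, and $\iota_\infty(\R^n)\subset\rad\mf h$. Put $\hat{\mf h}=\mf h+\R H$. The ideal $[\hat{\mf h},\rad\hat{\mf h}]$ consists of nilpotent elements, and it contains $\iota_\infty(\R^n)$ because $\ad H=-1$ there. By \cite{BT71}, this ideal lies in the nilradical of a parabolic subalgebra $\mf q\supset\hat{\mf h}$.

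Since $H\in\mf q$ is split, there is a split $H_1$ commuting with $H$ such that $\mf q$ is the sum of the nonpositive eigenspaces of $\ad H_1$. For small $\ve>0$, the element $H+\ve H_1$ still satisfies $F_i\subset\fg^{\leq\beta i}$, and it satisfies $\fu\subset\fg^{<-1}$. Dividing it by a number slightly greater than one contradicts the minimality of $\beta$.
\end{proof}

\subsection{Reaching a round scale}

\begin{proposition}\label{prop:round}
There are round scales $\ft\asymp\mf b$ and $\ft'\gtrsim\fs'$ such that $\psi$ is roughly continuous at $(\ft,\ft')$.
\end{proposition}
\begin{proof}
A round scale contained in $\mf b$ is comparable to $\mf b$. By Lemma~\ref{lem:soft}(a), the scales $\fs$ and $\fs'$ are both round or both thin. In the first case take $(c\fs,\fs')$.

In the second case, Proposition~\ref{prop:equivariance} gives an isomorphism $\Phi^0:\fl(\fs)\to\fl(\fs')$. Represent it by linear maps $\Phi^0_k:\fg\to\fg'$, and replace $\fs'_k$ by the comparable body $\Phi^0_k\fs_k$. For $r\in\{1,\frac12,\frac14,\dots\}$, put
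\[
\ft_{k,r}=\conv(\fs_k\cup r\mf b_k),\qquad\text{so that }[\ft_{k,r},\ft_{k,r}]\subset\ft_{k,r}.
\]
Say that $r$ is \emph{attained} at $k$ if there is a body $\ft'_k\subset\fg'$ such that
\begin{itemize}
\item $[\ft'_k,\ft'_k]\subset2\ft'_k$ and $\fs'_k\subset2\ft'_k$, and
\item $\psi$ and $\psi^{-1}$ are roughly continuous at $(\ft_{k,r},\ft'_k)$ and $(\ft'_k,\ft_{k,r})$.
\end{itemize}
If $r$ is small in terms of $k$, then $\ft_{k,r}=\fs_k$. For most $k$, such an $r$ is attained with $\ft'_k=\fs'_k$. Let $r_k$ be the largest attained value, and let $\ft,\ft'$ be the corresponding scales. By Lemma~\ref{lem:soft}(a), they are both round or both thin.

Suppose that they are thin, so that $r_k\to0$. By Proposition~\ref{prop:improve}, both $\psi$ and $\psi^{-1}$ are continuous at these scales. A copy of $\mf{sl}_2(\R)$ in $\fl(\fs)$ maps injectively to $\fl(\ft)$, because the Killing forms of both algebras are limits of the Killing form of $\fg$. So Proposition~\ref{prop:equivariance} gives an isomorphism $\Phi:\fl(\ft)\to\fl(\ft')$, represented by linear maps $\Phi_k$. By Lemma~\ref{lem:free}, $(\Phi_k-\Phi^0_k)\fs_k\subset o(1)\ft'_k$.

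Since $\ft_{k,2r_k}\asymp\ft_{k,r_k}$, the bodies $\Phi_k\ft_{k,2r_k}$ satisfy the first condition above with $1+o(1)$ in place of $2$. They satisfy the second because $\psi$ intertwines $Y$ with $\Phi Y$, and $\psi^{-1}$ does the reverse. Thus $2r_k$ is attained for most $k$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigidity}}
Take $\ft,\ft'$ from Proposition~\ref{prop:round}, and choose $a'_k\in G'$ with $a'_k\ft'_k\asymp B'$. Put
\[
\psi_k=a'_k\,\psi\,a_k^{-1},\qquad\iota'_k(t)=a'_k\,\iota'(kt).
\]
The frames $\iota'_k$ are bounded. Let $\iota'_\infty$ be their limit.

\subsubsection{The limit joining}
Let $\lambda$ be the limit of the measures $(\id,\psi_k)_*\mu$ on $X\times X'$. It is the image of the Loeb measure under
\[
x\mapsto(\lim a_kx_k,\ \lim a'_k\psi(x_k)).
\]
By Lemma~\ref{lem:critical}, this map is $\mathcal B(\fs)$-measurable and carries $\exp Y_t$ to $(\exp\iota_\infty(t),\exp\iota'_\infty(t))$. So $\lambda$ is invariant under all these elements. By Lemma~\ref{lem:mixing}, it is ergodic under one of the corresponding unipotent flows. Its second marginal is absolutely continuous and ergodic. So this flow is nontrivial on $X'$, and the marginal is $\mu'$.

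The measure $\lambda$ is not $\mu\times\mu'$. Indeed, let $x$ be distributed by $\mu$ and let $Y$ be uniform in a small fixed ball. The law of $(x,\exp(Y)x)$ is absolutely continuous with respect to $\mu\times\mu$. If $\lambda=\mu\times\mu'$, the law of $(\psi_k(x),\psi_k(\exp(Y)x))$ would therefore converge to $\mu'\times\mu'$. This contradicts rough continuity and the choice of $\ve_0$.

By Ratner's measure classification theorem \cite{Rat91}, $\lambda$ is the invariant measure on a closed orbit of the identity component $M$ of its stabilizer in $G\times G'$. The group $M$ projects onto both factors. If it met one factor nontrivially, the intersection would be a normal subgroup. This would act ergodically by irreducibility, forcing $\lambda=\mu\times\mu'$. So $M$ is the graph of an isomorphism, by which we identify $G'$ with $G$. Then $\iota'_\infty=\iota_\infty$. After conjugating $\Gamma'$, the group $\Gamma_0=\Gamma\cap\Gamma'$ is a lattice, and $\lambda$ is the image of Haar measure on $X_0=G/\Gamma_0$ under the pair of projections $(p,p')$.

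\subsubsection{Returning to $\psi$}
Let $\theta=1/(2[\Gamma:\Gamma_0])$. By Corollary~\ref{cor:separated}, the family $(\iota_k)$ is separated on $X'$. The maps $t\mapsto k^{-1}\rho(x,kt)$ are uniformly bi-Lipschitz. Take $\delta_0$ from Proposition~\ref{prop:main} with $\ve=\theta/4$. We can now fix one $k$ such that $\|\iota'_k-\iota_k\|\leq\delta_0$ and
\[
\psi_k(pz)=b(z)\,p'z,\qquad\|b(z)-1\|\leq\delta_0,
\]
for all $z$ in a set $E\subset X_0$ of measure at least $\theta$.

Apply Proposition~\ref{prop:main}(a) to the frames $\iota_k,\iota'_k$ and the points $p'z$ and $\psi_k(pz)$. Take for $A$ the set of times at which the orbit of $z$ visits $E\cap(p')^{-1}X'_\ve$. Integrating over $z$ shows that, for every $R$, the element $b(z)$ is $R$-good on a subset of $E$ of measure at least $\theta/2$. These subsets decrease with $R$. So on a set of positive measure, $b(z)$ is $R$-good for all $R$.

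By Lemma~\ref{lem:bodies}(b), vectors in the image of a frame have $|Y|_L\lesssim L^{-1}$, while all others have $|Y|_L\gtrsim1$. So such an element $b(z)$ maps the image of $\iota_k$ onto that of $\iota'_k$. Undoing the conjugations, we find that on a set of positive measure in $X_0$,
\begin{equation}\label{eq:final}
\psi(pz)=q(z)\,p'z\qquad\text{for some $q(z)\in G$ with $q(z)\fu=\fu'$.}
\end{equation}
The set where \eqref{eq:final} holds is $U$-invariant, hence conull. Two choices of $q(z)$ differ by an element that fixes $p'z$ and normalizes $\fu$, so $q(z)$ is almost surely unique by \ref{P:free}. It follows that
\[
q(u_tz)=u'_{\rho(pz,t)}\,q(z)\,u_{-t}\in U'q(z).
\]
By ergodicity, there is a single $q$ with $qUq^{-1}=U'$ and
\[
\psi(g\Gamma)\in U'q\,g\Gamma'\qquad\text{for almost every }g\in G.
\]

It remains to show that $\Gamma=\Gamma'$. Let $\gamma\in\Gamma$. Comparing $g$ with $g\gamma$ gives $g\gamma\Gamma'\in Ug\Gamma'$ for almost every $g$. So for some $\gamma'\in\Gamma'$, we have $g\gamma\gamma'g^{-1}\in U$ on a set of positive measure, and \ref{P:free} forces $\gamma\gamma'=e$. Here \ref{P:free} applies although $\gamma\gamma'$ need not lie in a lattice: by analyticity all conjugates of $\gamma\gamma'$ lie in the algebraic group $U$, which contains no nontrivial normal subgroup of $G$. Thus $\Gamma\subset\Gamma'$.

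Conversely, if $\gamma'\in\Gamma'$, then $\psi(g\gamma'\Gamma)$ and $\psi(g\Gamma)$ lie on one $U'$-orbit. Hence $g\gamma'\Gamma\in Ug\Gamma$ for almost every $g$, and the same argument gives $\gamma'\in\Gamma$. Undoing the identification of $(G',\Gamma')$ with $(G,\Gamma)$ completes the proof of Theorem~\ref{thm:rigidity}.\qed

\end{document}
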